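\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ovl}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\db}{\ovl{\partial}}
\newcommand{\st}{\rightsquigarrow}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mx}{mx}
\DeclareMathOperator{\supp}{supp}
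\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Stabilized embeddings and rational curves]{Stabilized symplectic embeddings, positive cycles, and rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that pseudoholomorphic spheres are the only obstruction to embedding an ellipsoid, or a concave toric domain, into a closed symplectic manifold after sufficiently many stabilizations. The number of stabilizations may depend on the size of the stabilizing ball, and the embedding can be made to avoid a given analytic subset. In dimension four we prove the converse. This solves the stabilized ellipsoid embedding problem, in the limit of many stabilizations, for all closed symplectic four-manifolds and all four-dimensional convex toric domains, including all ellipsoids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

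\subsection{Overview}

A stabilized embedding problem asks when $Z\times\C^N$ embeds symplectically into $X\times\C^N$. Guth \cite{Guth} discovered that such problems are unexpectedly flexible, and Hind--Kerman \cite{HK} showed that rational pseudoholomorphic curves nevertheless obstruct them. Siegel \cite{HSC} organized these obstructions into capacities using symplectic field theory. McDuff--Siegel \cite{MS1} then defined elementary versions $\wt{\mathfrak g}_k$ by a max-min over almost complex structures and rational curves, and computed them for four-dimensional convex toric domains.

Behind this work lies the expectation that rational curves give \emph{all} of the obstructions when $Z$ is an ellipsoid. McDuff--Siegel proved this when $X$ is the four-ball or a monotone del Pezzo surface of degree at least six \cite{MS3}, and they conjecture it for every closed symplectic four-manifold \cite[(1.2.3)]{MS4}. For other ellipsoidal targets it is known in special cases, such as certain integral aspect ratios \cite{CHS}. In these results the matching embeddings are either four-dimensional or variants of Hind's folding \cite{Hind}. What has been missing is a way to pass from the \emph{absence} of curves to the \emph{existence} of an embedding.

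This paper provides one, at the price of letting $N$ be large. We prove two things:
\begin{enumerate}
\item In any dimension, if a single almost complex structure has no sphere whose area is too small for its singularity at a given point, then the stabilized embedding exists.
\item In dimension four, any such sphere for a generic almost complex structure obstructs the embedding for all $N$.
\end{enumerate}

\subsection{Statement of main results}

Let $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$ be the moment map of $\C^n$, and let $B^{2N}(S)$ be the closed ball of capacity $S$.

\begin{definition}\label{def:stable}
We say that $Z$ \textbf{stably embeds} into $X$, and write $Z\st X$, if for every compact $K\subset Z$ and every $S>0$ there is an $N$ such that $K\times B^{2N}(S)$ embeds symplectically into $X\times\C^N$.
\end{definition}

If one value of $N$ works then so does every larger one. An embedding of $Z\times\C^N$ into $X\times \C^N$ implies $Z\st X$.

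Let $P\subset\R^n_{\ge0}\setminus\{0\}$ be a finite set which meets every coordinate axis. Put
\[
Z_P:=\{z\in\C^n\mid \mu(z)\notin\conv(P)+\R^n_{\ge0}\},\qquad [v]_P:=\min_{m\in P}\langle m,v\rangle
\]
for $v\in(0,\infty]^n$, where $0\cdot\infty=0$. The sets $Z_P$ are the open polyhedral concave toric domains, and every concave toric domain can be approximated by them. For $P=\{a_1e_1,\dots,a_ne_n\}$ we get the open ellipsoid $E(a_1,\dots,a_n)$, and $[v]_P=\min_i a_iv_i$.

Let $(M^{2n},\om)$ be a closed connected symplectic manifold, let $Y\subset M$ be closed and nowhere dense, possibly empty, and fix $x_0\in M\setminus Y$. An \textbf{admissible pair} $(J,z)$ consists of
\begin{itemize}
\item an $\om$-tame almost complex structure $J$, integrable near $Y\cup\{x_0\}$, for which $Y$ is an analytic subset, and
\item holomorphic coordinates $z=(z_1,\dots,z_n)$ centered at $x_0$.
\end{itemize}
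We assume that such pairs exist. Given a nonconstant $J$-holomorphic sphere $u:\PP\to M$ and $\zeta\in u^{-1}(x_0)$, let $\ord_\zeta u$ be the vector of vanishing orders of $z_1\circ u,\dots,z_n\circ u$ at $\zeta$. We call $u$ \textbf{short} if for some such $\zeta$ its area satisfies
\[
\om(u)<[\ord_\zeta u]_P .
\]
Only one branch of $u$ enters this inequality.

\begin{thm}\label{thm:main}
If some admissible pair has no short sphere, then $Z_P\st M\setminus Y$.
\end{thm}

\begin{thm}\label{thm:four}
If $\dim M=4$, the following are equivalent:
\begin{enumerate}
\item[(i)] $Z_P\st M\setminus Y$;
\item[(ii)] $Z_P\st M$;
\item[(iii)] no generic admissible pair has a short sphere;
\item[(iv)] some admissible pair has no short sphere.
\end{enumerate}
\end{thm}

The meaning of ``generic'' is given in \S\ref{subsec:generic}. For a symplectic four-manifold $X$ put
\[
c^\infty_X(a):=\inf\{c>0\mid E(1/c,a/c)\st X\}.
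\]
If $X$ is a convex toric domain whose moment polygon is Delzant, let $M_X$ be the closed toric manifold with the same polygon. The interior of $X$ is $M_X\setminus Y$ for a union $Y$ of toric divisors. Theorem~\ref{thm:four} therefore gives:

\begin{cor}\label{cor:formula}
For every closed connected symplectic four-manifold $M$ and any generic admissible pair, we have
\begin{equation}\label{eq:formula}
c_M^\infty(a)=\sup\frac{\min(p,aq)}{\om(u)},
\end{equation}
where the supremum is over simple spheres $u$ having a branch of orders $(p,q)$ at $x_0$, and is zero if there are none. For a Delzant convex toric domain $X$ we have $c^\infty_X=c^\infty_{M_X}$.
\end{cor}

By monotonicity and scaling, this determines $c_X^\infty$ for every four-dimensional convex toric domain, and in particular for every ellipsoid $E(1,b)$.

\begin{rmk}[Relationship with the McDuff--Siegel conjecture]
The conjecture in \cite{MS4} has the form \eqref{eq:formula}, with two differences. First, it concerns embeddings of $E\times\C$ into $M\times\C$. Our $N$ comes from a compactness argument and depends on $K$ and $S$, and the problem for a fixed $N$ remains open. Second, the conjecture uses only curves with $\gcd(p,q)=1$ and $c_1(u)=p+q$. We show that the remaining curves also obstruct, but we do not decide whether they are redundant.
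\end{rmk}

\begin{rmk}[Relationship with $\wt{\mathfrak g}_k$]
In the spirit of \cite{MS1}, consider the max-min $\sup_{(J,z)}\inf_{(u,\zeta)}\om(u)/[\ord_\zeta u]_P$. Theorem~\ref{thm:main} says that it is a lower bound for $\sup\{\lambda\mid Z_{\lambda P}\st M\setminus Y\}$. Theorem~\ref{thm:four} says that in dimension four the two numbers are equal, and that every generic pair attains the maximum. We do not claim equality in higher dimensions.
\end{rmk}

\begin{rmk}[Relationship with Seshadri constants]
On a projective manifold, an ellipsoid embeds if the analogous inequality holds for curves of \emph{every} genus, with the contributions of \emph{all} branches added together; see \cite{MP,EV,Evans}. Theorem~\ref{thm:main} needs no integrability away from $Y\cup\{x_0\}$, and it says that stabilization removes both the genus and the extra branches.
\end{rmk}

\subsection{Examples and applications}

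The first application gives intervals on which the capacities of \cite{MS1} are sharp for ellipsoidal targets. The value at $a=k$ agrees with the one found in \cite{CHS}.

\begin{cor}\label{cor:steps}
Let $b\ge3$ and $k\ge b+3$ be integers of opposite parity. Then
\[
c^\infty_{E(1,b)}(a)=\frac{2\min(a,k)}{k+b-1}\qquad\text{for}\qquad k-\frac{2b-4}{k+b-5}\le a\le k+\frac{2b-4}{2b-3}.
\]
\end{cor}

\begin{example}
Taking $b=3$ and $k=8$ gives $c^\infty_{E(1,3)}(26/3)=8/5$. By volume, a four-dimensional embedding needs a factor of at least $\sqrt{26}/3\approx1.70$. The folding bound $2a/(a+b-1)$ used in \cite{CHS} is $13/8$. So neither construction reaches the optimum.
\end{example}

The next statement is a stabilized analogue of a four-dimensional fact from \cite{CFS}.

\begin{cor}\label{cor:poly}
For every integer $k\ge1$, the ellipsoid $E(1,2k)$ and the polydisk $P(1,k)$ have the same function $c^\infty$.
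\end{cor}

In any dimension, an index count gives a numerical criterion in terms of the Gutt--Hutchings capacities \cite{GH}.

\begin{cor}\label{cor:ball}
If $c^{\rm GH}_{(n+1)d-1}(Z_P)\le d$ for all $d\ge1$, then $Z_P\st B^{2n}(1)$.
\end{cor}

Here is an outline of the proof of Theorem~\ref{thm:main}. Following Sullivan \cite{Sullivan} (see \cite{Cattalani} for a recent use of this method), the Hahn--Banach theorem produces the embedding unless some closed positive current has a large Lelong number at a point. Such currents are usually very far from being curves. We therefore twist the almost complex structure on $M\times\C^N$ by Gromov's graph construction \cite{Gromov}, so that lifting a curve means solving equations $\db w=\nu$. On a sphere these can always be solved with one prescribed value. In positive genus, or with two prescribed values, they are overdetermined. (The model is Serre's affine bundle over an elliptic curve, which contains no compact curve.) If no twist gives the embedding, we obtain in \S\ref{sec:duality} a current on which \emph{all} such equations can be solved. In \S\ref{sec:sphere} we use the solutions to build a meromorphic function of degree one on this current. Its inverse is a short sphere.

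\section{Preliminaries on positive cycles}

In \S\ref{subsec:cycles} we fix conventions for currents. In \S\ref{subsec:towers} we introduce the twisted stabilizations, and in \S\ref{subsec:lelong} we prove the two inequalities for Lelong numbers that we will need.

\subsection{Cycles}\label{subsec:cycles}

A \textbf{positive current} on an almost complex manifold with a metric is a functional on two-forms of the form $T(\sigma)=\int\sigma(v,Jv)\,dm(v)$, where $m$ is a finite positive measure on the unit tangent bundle. The total measure is the \textbf{mass}. Equivalently, $T$ has finite mass, kills forms of type $(2,0)$ and $(0,2)$, and is nonnegative on $i\beta\wedge\ovl\beta$ for all $(1,0)$-forms $\beta$. A \textbf{cycle} is a closed positive current. We write $T'\le T$ if $T-T'$ is positive.

For a Borel one-form $\beta$ put
\[
\|\beta\|^2:=\int\big(|\beta(v)|^2+|\beta(Jv)|^2\big)\,dm(v).
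\]
Then $|T(\beta\wedge\gamma)|\le\|\beta\|\|\gamma\|$ and $T(i\,df\wedge d\ovl f)=\|\partial f\|^2-\|\db f\|^2$.

We normalize $d^cf=-\frac1{4\pi}df\circ J$, so that $dd^c\log|t|^2=\delta_0$ on $\C$. The forms $df\wedge d^cg$ and $dg\wedge d^cf$ agree on complex lines. Hence a cycle satisfies $T(f\,dd^cg)=T(g\,dd^cf)$ when $f$ has compact support.

\subsection{Towers}\label{subsec:towers}

We define \textbf{labels}, \textbf{index sets} $I$, and almost complex structures $J_I$ on $W_I:=M\times\C^I$ by a simultaneous recursion, starting from $J_\varnothing=J$.
\begin{itemize}
\item A label is a pair $\alpha=(I_\alpha,\nu_\alpha)$, where $I_\alpha$ is an index set and $\nu_\alpha$ is a smooth $(0,1)$-form on $W_{I_\alpha}$ with compact support in $(M\setminus\{x_0\})\times\C^{I_\alpha}$.
\item An index set is a finite set $I$ of labels such that $I_\alpha\subset I$ for all $\alpha\in I$.
\item The $(1,0)$-forms of $J_I$ are spanned by those of $M$ and the forms $dw_\alpha-\nu_\alpha$, where $w_\alpha$, $\alpha\in I$, are the coordinates of $\C^I$.
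\end{itemize}
Thus $\db w_\alpha=\nu_\alpha$. Given $\nu$ on $W_I$, to \textbf{adjoin a solution} of $\db w=\nu$ means to pass to the index set $I\cup\{(I,\nu)\}$.

Index sets are directed by inclusion, and the projections $W_{I'}\to W_I$ are holomorphic. Over a small ball around $x_0$, the structure $J_I$ is the integrable product one. It extends smoothly to $\ovl W_I:=M\times(\PP)^I$, since near $w_\alpha=\infty$ we can use the form $d(1/w_\alpha)+\nu_\alpha/w_\alpha^2$.

We give $W_I$ the product metric with flat fibers, for which $J_I$ has bounded derivatives. If the constants $\eps_\alpha>0$ are chosen successively small, then
\[
\Omega_I:=\om+\sum_{\alpha\in I}\eps_\alpha\tfrac i2\,dw_\alpha\wedge d\ovl w_\alpha
\]
tames $J_I$ uniformly. The same is true on $\ovl W_I$ with Fubini--Study forms on the factors.

The following is the Skoda--El Mir theorem, with Sibony's proof \cite{Sibony}.

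\begin{lemma}\label{lem:extension}
Let $\hat Y$ be the preimage of $Y$, or of $x_0$, in $W_I$ or $\ovl W_I$. A positive current which has no mass on $\hat Y$ and is closed on its complement is closed.
\end{lemma}
\begin{proof}
Locally $\hat Y=\{\psi=-\infty\}$, where $\psi=\log\sum|f_j|^2<0$ and the $f_j$ are holomorphic functions pulled back from $M$. Let $\kappa$ be smooth, convex and nondecreasing, with $\kappa=0$ on $(-\infty,-1]$ and $\kappa(0)=1$. Put $v_k=\kappa(\psi/k)$. For compactly supported $\chi\ge0$ we have
\[
2T(\chi\,dv_k\wedge d^cv_k)\le T(\chi\,dd^cv_k^2)=T(v_k^2\,dd^c\chi)\le C.
\]
So $dv_k$ is locally bounded in $L^2$. It tends to zero almost everywhere, hence locally in $L^1$. Therefore $T(d\beta)=\lim T(v_k\,d\beta)=-\lim T(dv_k\wedge\beta)=0$.
\end{proof}

A cycle $T$ on $\ovl W_I$ is \textbf{horizontal} if $T(w_\alpha^*\sigma)=0$ for every $\alpha\in I$ and every two-form $\sigma$ on $\PP$. It is enough to test this on one of the cohomologous forms
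\[
\tau_\lambda:=\frac{\lambda^2\,i\,dt\wedge d\ovl t}{2\pi(\lambda^2+|t|^2)^2},\qquad\lambda>0 .
\]

\begin{lemma}\label{lem:horizontal}
Let $T$ be a horizontal cycle on $\ovl W_I$.
\begin{enumerate}
\item[(a)] Its mass is at most $C_IT(\om)$.
\item[(b)] Every cycle $T'\le T$ is horizontal.
\item[(c)] We have $\|\one_{w_\alpha\ne\infty}\,dw_\alpha\|<\infty$.
\item[(d)] It has no mass over $x_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), evaluate $T$ on the taming form. On unit complex lines we have $w_\alpha^*\tau_\lambda\ge-C\lambda^{-2}$. Letting $\lambda\to\infty$ shows that every cycle is nonnegative on $w_\alpha^*\tau_1$, and applying this to $T'$ and $T-T'$ gives (b). For (c), multiply $T(w_\alpha^*\tau_\lambda)=0$ by $\lambda^2$. The locus $w_\alpha=\infty$ contributes nonnegatively, so monotone convergence gives $\|\one_{w_\alpha\ne\infty}\partial w_\alpha\|\le\|\nu_\alpha\|$.

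For (d), the part $T'$ of $T$ over $x_0$ is a cycle by Lemma~\ref{lem:extension}, and it is horizontal by (b). Since $\om$ is exact near $x_0$ we have $T'(\om)=0$. So $T'=0$ by (a).
\end{proof}

\subsection{Lelong numbers}\label{subsec:lelong}

Let $\mx$ denote a regularized maximum \cite[I.5.18]{Demailly}. It is smooth, convex and nondecreasing, it satisfies $\max\le\mx\le\max+1$ and $\mx(t)=t$, and any argument lying at least $2$ below the maximum can be dropped.

Fix $P$ and $\Lambda\ge1$. Near $o_I:=(x_0,0)\in W_I$ define
\[
\varphi:=\mx_{m\in P}\Big(\sum_i m_i\log|z_i|^2\Big),\qquad \varphi_I:=\mx\big(\varphi,\ (\Lambda\log|w_\alpha|^2)_{\alpha\in I}\big).
\]
These are plurisubharmonic (psh), and smooth away from $x_0$ and $o_I$ respectively. A \textbf{cutoff at $o_I$} is a smooth function with values in $[0,1]$ which equals $1$ near $o_I$ and has compact support over a ball where $J_I$ is the product structure and $\varphi<0$. We take this ball disjoint from $Y$. Demailly's generalized Lelong number \cite[Ch.~III]{Demailly} of a cycle is
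\[
\ell_I(T):=\inf_\chi T(\varphi_I\,dd^c\chi),
\]
where $\chi$ runs over cutoffs at $o_I$. For large $s$ we have
\[
T(\varphi_I\,dd^c\chi)=T\big(\chi\,dd^c\mx(\varphi_I,-s)\big),
\]
so this quantity is nonnegative and monotone in $\chi$. It follows that $\ell_I$ is affine and weakly upper semicontinuous. For a holomorphic curve, $\ell_I$ is a sum over the branches through $o_I$. A branch with nonconstant projection to $M$ of orders $v$ contributes at most $[v]_P$.

\begin{lemma}\label{lem:compare}
Let $T$ be a horizontal cycle on $\ovl W_I$ and let $I_0\subset I$ be any subset. Let $\psi$ be a psh function of $(z,(w_\alpha)_{\alpha\in I_0})$ which is smooth away from the origin and satisfies $\psi\le\varphi_I+O(1)$ near $o_I$. Let $\chi$ be a cutoff at the origin in these variables, supported over a ball where $J_I$ is the product structure. Then $\ell_I(T)\le T(\psi\,dd^c\chi)$.
\end{lemma}
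\begin{proof}
Take $0<\lambda<1$ and a cutoff $\eta\le\chi$ at $o_I$. Put $\Phi_s=\mx(\psi+s,\lambda\varphi_I)$ and $\Psi_s=\mx(\psi+s,0)$. Since $\Phi_s$ is psh and equals $\lambda\varphi_I$ near $o_I$, we have $\lambda\ell_I(T)\le T(\Phi_s\,dd^c\eta)$.

On $\supp d\eta$ the difference $\Phi_s-\Psi_s$ is bounded uniformly in $s$, and it vanishes where $\psi+s\ge2$. So it tends to zero almost everywhere by Lemma~\ref{lem:horizontal}(d). Finally, for large $s$,
\[
T(\Psi_s\,dd^c\eta)=T(\eta\,dd^c\Psi_s)\le T(\chi\,dd^c\Psi_s)=T(\psi\,dd^c\chi).\qedhere
\]
\end{proof}

In particular, \emph{the Lelong number of a horizontal cycle does not decrease under the projections $\ovl W_{I'}\to\ovl W_I$.}

For the second consequence, put $\sigma_\rho:=\Lambda^{-1}dd^c\mx(\Lambda\log|t/\rho|^2,0)$. This is a nonnegative rotation invariant form on $\C$ with integral one, supported in $\rho/3\le|t|\le3\rho$.

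\begin{lemma}\label{lem:zeros}
Let $T$ be a horizontal cycle on $\ovl W_I$, and let $w=w_\alpha$ for some $\alpha\in I$. Let $\chi_0$ be a cutoff at $x_0$ in $M$ over whose support $J_I$ is the product structure. Then for all $\rho>0$,
\[
\ell_I(T)\le\Lambda\,T(\chi_0\,w^*\sigma_\rho)+C_0\,T(\one_{|w|\le3\rho}\,\om),
\]
where $C_0$ depends on $\chi_0$ but not on $I$, $\alpha$ or $\rho$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:compare} to $\psi=\mx(\Lambda\log|w/\rho|^2,\varphi)$ and $\chi=\chi_0(z)\chi'(w)$, where $\chi'=1$ on $\{|w|\le3\rho\}$. With $\Psi=\mx(\Lambda\log|w/\rho|^2,0)$ we have
\[
T(\psi\,dd^c\chi)=T(\chi_0\,dd^c\Psi)+T\big((\psi-\Psi)\,dd^c\chi_0\big).
\]
The function $\psi-\Psi$ vanishes for $|w|\ge3\rho$ and is bounded by $|\varphi|+3$.
\end{proof}

\section{From cycles to embeddings}\label{sec:duality}

In \S\ref{subsec:HB} we show that horizontal cycles with large Lelong number are the only obstruction to an embedding. In \S\ref{subsec:extremal} we assemble these cycles, as $I$ varies, into a single indecomposable object.

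\subsection{Duality}\label{subsec:HB}

Put $P_I:=P\cup\{\Lambda e_\alpha\mid\alpha\in I\}\subset\R^n\times\R^I$.

\begin{prop}\label{prop:HB}
Suppose that for some $I$ and some cutoff $\chi$ at $o_I$, every nonzero horizontal cycle on $\ovl W_I$ satisfies $T(\varphi_I\,dd^c\chi)<T(\om)$. Then every compact subset of $Z_{P_I}$ embeds symplectically into $(M\setminus Y)\times\C^I$.
\end{prop}
\begin{proof}
Put $U=(M\setminus Y)\times\C^I$ and $\sigma=\Omega_I-\varphi_I\,dd^c\chi$.

\emph{Step 1: some $\sigma+d\beta$, with $\beta$ compactly supported in $U$, tames $J_I$.}
Regard two-forms as functions on the space of vectors $v\in TU$ with $\Omega_I(v,J_Iv)=1$. The functions $\sigma$ and $d\beta$ extend continuously to the one-point compactification of this space, with values $1$ and $0$ at infinity. Suppose that no $\sigma+d\beta$ is positive. The Hahn--Banach theorem then gives a probability measure which kills all $d\beta$ and is nonpositive on $\sigma$. Discarding its atom at infinity leaves a nonzero positive current $T$ of finite mass, closed on $U$, with $T(\sigma)\le0$.

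By Lemma~\ref{lem:extension}, $T$ is closed on $W_I$. Using exhausting cutoff functions with gradients tending to zero, we see that it is a cycle on $\ovl W_I$. The number $T(w_\alpha^*\tau_\lambda)$ is independent of $\lambda$ and is $O(\lambda^{-2})$, so $T$ is horizontal. Multiplying by $\lambda^2$ and letting $\lambda\to\infty$ gives
\begin{equation}\label{eq:flat}
T(dw_\alpha\wedge d\ovl w_\alpha)=0 .
\end{equation}
Thus $T(\sigma)=T(\om)-T(\varphi_I\,dd^c\chi)>0$, a contradiction.

\emph{Step 2: we may assume that $\sigma+d\beta$ is the standard form $\om_0$ of the coordinates $(z,w)$ near $o_I$.}
Near $o_I$ it equals $\om_0+d\gamma$ with $|\gamma|=O(r)$, where $r$ is the distance to $o_I$. Replace $\gamma$ by $\eta\gamma$, where $\eta$ increases from $0$ to $1$ and $r|d\eta|$ is small. The result is a convex combination of two taming forms plus a small error.

\emph{Step 3: the embedding.}
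Put $\varphi^s=\mx(\varphi_I,-s)$ and
\[
\Omega^s:=\Omega_I+d\beta+d(\chi\,d^c\varphi^s-\varphi^s\,d^c\chi).
\]
For large $s$ this agrees on complex lines with $\sigma+d\beta+\chi\,dd^c\varphi^s$, so it tames $J_I$. By Moser's argument with compact support, $(U,\Omega^s)$ is symplectomorphic to $(U,\Omega_I)$. The latter is the standard product after rescaling the $w_\alpha$.

Let $t_j$ be the logarithms of the squared moduli of the coordinates $(z,w)$. On a fixed small polydisk $\{t_j<t_*\}$, with $t_*<0$, we have $\Omega^s=dd^cH$ for the convex function $H(t)=\pi\sum_je^{t_j}+\varphi^s$. This is a toric K\"ahler form with moment map $\nabla H$. So the polydisk is symplectomorphic to the toric domain with the same moment image.

It remains to see that for large $s$ this image contains a given compact set $K\subset\mu(Z_{P_I})$. For each $x\in K$ there is a vector $\xi$ with positive entries and $\langle x,\xi\rangle<[\xi]_{P_I}-1$, and finitely many $\xi$ suffice. Suppose first that all $x_j>0$, and maximize $\langle x,t\rangle-H(t)$ over $\{t_j\le t_*\}$. This function tends to $-\infty$ at infinity. On each face $t_j=t_*$ it is bounded above independently of $s$ and $x$, because $P_I$ meets the $j$th axis. At $t=-R\xi$ it is at least $R-C$, provided that $s\ge R[\xi]_{P_I}$. For $R$ and $s$ large the maximum is therefore interior, and there $\nabla H=x$. If some $x_j$ vanish, the same argument applies on the corresponding coordinate subspace.
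\end{proof}

\subsection{An extremal system}\label{subsec:extremal}

A \textbf{system} is a family $T=(T_I)$ of horizontal cycles, one for each index set, which is compatible with the projections and satisfies $T(\om)=1$. We write $T(\sigma)$ and $\|\beta\|$ for forms on any level. By Lemma~\ref{lem:horizontal}(a), systems form a compact convex set in the product of the weak topologies. The function $\ell(T):=\inf_I\ell_I(T_I)$ is the limit of a decreasing net, so it is affine and upper semicontinuous.

The next section proves the following.

\begin{prop}\label{prop:sphere}
If $T$ is an extreme point of the set of systems and $\ell(T)\ge1$, then there are a nonconstant $J$-holomorphic sphere $u$ and a point $\zeta\in u^{-1}(x_0)$ with $\om(u)\le[\ord_\zeta u]_P$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $K\subset Z_P$ and $S$. After shrinking $P$ slightly we still have $K\subset Z_{\lambda P}$ for some $\lambda<1$, and now $\om(u)>[\ord_\zeta u]_P$ for all $(u,\zeta)$. Choose $\Lambda\ge 1$ with $\Lambda>S/(1-\lambda)$. Then $K\times B^{2|I|}(S)\subset Z_{P_I}$ for every $I$.

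Suppose that the hypothesis of Proposition~\ref{prop:HB} fails for all $I$ and $\chi$. By compactness and monotonicity in $\chi$, for each $I$ the horizontal cycles with $T(\om)=1\le\ell_I(T)$ form a nonempty compact set. The projections map these sets to one another, so their inverse limit contains a system with $\ell\ge1$. By Bauer's maximum principle, $\ell$ attains its maximum at an extreme point. Proposition~\ref{prop:sphere} now gives a contradiction.
\end{proof}

\section{Extremal systems are spheres}\label{sec:sphere}

Throughout this section $T$ is an extreme system with $\ell(T)\ge1$. In \S\ref{subsec:ergodic} we record what extremality gives. In \S\ref{subsec:atoms} we show that the slices of $T$ by holomorphic functions are atomic, and in \S\ref{subsec:density} that its support is two-dimensional. The passage from atomic slices to a curve is in the spirit of the rectifiability criterion of \cite{AK}. The sphere is constructed in \S\ref{subsec:uniform}.

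\subsection{Ergodicity}\label{subsec:ergodic}

By extremality and Lemma~\ref{lem:horizontal}(a),(b), any compatible family of cycles $T'_I\le T_I$ is a constant multiple of $T$.

\begin{lemma}\label{lem:ergodic}
Let $b_k:\ovl W_{I_k}\to[0,1]$ be smooth, with $\|db_k\|\to0$ and $T(b_k\om)\to\gamma$. Then $T(b_k\sigma)\to\gamma\,T(\sigma)$ for every two-form $\sigma$ on any $\ovl W_I$.
\end{lemma}
\begin{proof}
Since $T(b_k\,d\beta)=-T(db_k\wedge\beta)\to0$, every cluster point of $b_kT$ is a compatible family of cycles dominated by $T$. So it equals $\gamma T$.
\end{proof}

Apply this to $b(w_\alpha/k)$, where $b$ is a bump function equal to $1$ near $0$, using Lemma~\ref{lem:horizontal}(c). We find that $\{w_\alpha=\infty\}$ carries all of the mass or none of it. Since $\ell(T)>0$, it carries none. Thus $T_I$ is a cycle of finite mass on $W_I$ with its flat fiber metric. Let $\Sigma_I\subset W_I$ be its support.

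Cutting off at infinity shows that $T(d\beta)=0$ whenever $\beta$ is smooth near $\Sigma_I$ and both $\beta$ and $d\beta$ are bounded on $\Sigma_I$. Equation \eqref{eq:flat} also holds, by the same proof as before. Together these give
\begin{equation}\label{eq:energy}
\|dv\|^2=2\|\db v\|^2\qquad\text{for } v=h-w_\alpha,
\end{equation}
whenever $h$ is smooth and bounded with bounded differential.

\subsection{Slices are atomic}\label{subsec:atoms}

Let $f$ be a holomorphic function on an open set $O\subset(M\setminus\{x_0\})\times\C^I$. For $\chi\in C_c^\infty(O)$ define a distribution $\theta_\chi$ on $\C$ by $\int\theta_\chi\,\sigma=T(\chi f^*\sigma)$. For test one-forms $\gamma$ we have
\begin{equation}\label{eq:BV}
\int\theta_\chi\,d\gamma=-T(d\chi\wedge f^*\gamma),
\end{equation}
so $\theta_\chi$ is a function of bounded variation. By disintegration there are Radon measures $\mu_c$ on $\Sigma_I\cap f^{-1}(c)$ with $\mu_c(\chi)=\theta_\chi(c)$ for almost every $c$. We call them the \textbf{slices} of $f$.

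\begin{prop}\label{prop:atoms}
There is $\delta>0$, depending only on $\Lambda$, such that for every $f$ and almost every $c$, each point of $\supp\mu_c$ is an atom of mass at least $\delta$.
\end{prop}

The idea is to adjoin a function $w$ with poles along a small piece of the slice. Its degree is controlled by the mass of that piece. On the other hand $w$ vanishes at the base point, where $T$ has a definite Lelong number.

\begin{proof}
Let $\chi_1,\chi_2,\chi_3\in C^\infty_c(O,[0,1])$, each equal to $1$ near the support of the previous one. By using a countable family of such triples, it suffices to show that for almost every $c$,
\[
\theta_{\chi_1}(c)>0\quad\Longrightarrow\quad\theta:=\theta_{\chi_3}(c)\ge\delta .
\]
Almost every $c$ is a Lebesgue point of both functions and has the property that
\begin{equation}\label{eq:tube}
\text{the mass of $T_I$ in $\supp\chi_3\cap\{|f-c|\le r\}$ is $O(r^2)$.}
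\end{equation}
Fix such a $c$ with $\theta_{\chi_1}(c)>0$, and translate so that $c=0$. Let $\eps$ be small and put $L=\log(1/\eps)$. Constants $C$ depend only on $\Lambda$. Constants in $O(\cdot)$ may depend on the data fixed so far, but not on $\eps$.

Fix a smooth function $g$ on $\C$ with $g(t)=1/t$ for $|t|\ge1$, and put $g_\eps(t)=\eps^{-1}g(t/\eps)$. Adjoin a solution of
\[
\db w=\nu:=\chi_1\,\db(g_\eps\circ f),
\]
and put $v=\chi_1g_\eps(f)-w$. Then $\db v=g_\eps(f)\db\chi_1$. By \eqref{eq:energy} and \eqref{eq:tube},
\begin{equation}\label{eq:wv}
\|dw\|^2=O(\eps^{-2}),\qquad\|dv\|^2=O(L).
\end{equation}
Fix a smooth $\eta:\R\to[0,1]$ equal to $1$ on $(-\infty,-\frac34]$ and to $0$ on $[-\frac12,\infty)$. Put
\[
\xi:=1-\chi_2\,\eta(L^{-1}\log|f|).
\]
This vanishes near $\supp\nu$, so $w$ is holomorphic on $\supp\xi$. Since $0$ is a Lebesgue point of $\theta_{\chi_3}$ and $\theta>0$, for small $\eps$ we have
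\begin{equation}\label{eq:xi}
\|d\xi\|^2\le \frac{C}{L^{2}}\int_{\eps^{3/4}\le|t|\le\eps^{1/2}}\frac{\theta_{\chi_3}(t)}{|t|^2}\,dA+O(\eps)\le \frac{C\theta}{L} .
\end{equation}

For $r<R$ put $m(t)=\int_{|t'|\le|t|}(\sigma_r-\sigma_R)\in[0,1]$ and $\lambda_{r,R}=\frac{m}{2\pi}\,d\arg t$. Then $d\lambda_{r,R}=\sigma_r-\sigma_R$, and a change of variables gives
\begin{equation}\label{eq:lambda}
\int_r^R\sigma_\rho\,\frac{d\rho}\rho=\frac{m\,dA}{2\pi|t|^2}\ \ge\ 2\pi\,|\lambda_{r,R}|^2\,dA .
\end{equation}

\emph{Step 1: the degree of $w$ is at most $C\theta$.}
Put $R=\eps^{-2}$ and $n(\rho)=T(\xi^2w^*\sigma_\rho)\ge0$. Let $n_*$ be the maximum of $n$ on $[\eps,R]$. By \eqref{eq:wv} we have $n(R)=O(\eps^2)$. For $\eps\le\rho<R$, inequality \eqref{eq:lambda} and holomorphicity give $\|\xi\,w^*\lambda_{\rho,R}\|^2\le CLn_*$. Hence by \eqref{eq:xi},
\[
n(\rho)-n(R)=-2T(\xi\,d\xi\wedge w^*\lambda_{\rho,R})\le C\sqrt{\theta n_*}.
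\]
It follows that $n_*\le C\theta$ for small $\eps$.

\emph{Step 2: $w$ is rarely small on the annulus $|f|\approx s$, where $s:=1/L$.}
Let $\kappa$ be the $(0,1)$-form on $\C$ with $d(1/t)\wedge\kappa=\sigma_s$. It is supported in $s/3\le|t|\le3s$, with $|\kappa|\le C$ and $|d\kappa|\le C/s$. Over this annulus $w=\chi_1/f-v$ is holomorphic. Expand the identity
\[
T\Big(d\Big(\frac{\chi_2\,w}{1+|w|^2}\,f^*\kappa\Big)\Big)=0 .
\]
The term containing $d\ovl w$ has type $(0,2)$ and drops out. By \eqref{eq:tube}, the terms containing $d\chi_2$ and $d\kappa$ are $O(s)$. The remaining term is $\chi_2(1+|w|^2)^{-2}$ times
\[
dw\wedge f^*\kappa=\chi_1f^*\sigma_s+(f^{-1}d\chi_1-dv)\wedge f^*\kappa .
\]
By \eqref{eq:tube} and \eqref{eq:wv}, the second summand contributes $O(s\sqrt L)$. Thus
\begin{equation}\label{eq:annulus}
T\big((1+|w|^2)^{-2}\chi_1f^*\sigma_s\big)=O(L^{-1/2}).
\end{equation}

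\emph{Step 3: $w$ is rarely small anywhere.}
Put $b=\xi\,\eta(L^{-1}\log|w|)$. By Step 1, \eqref{eq:xi} and the equality in \eqref{eq:lambda}, we have $\|db\|^2=O(1/L)$. Choose a sequence $\eps\to0$ along which $T(b\,\om)$ converges, say to $\gamma$.

For fixed $r<1$, Stokes' theorem and \eqref{eq:tube} give
\[
T\big(b\chi_1f^*(\sigma_r-\sigma_s)\big)=T\big(d(b\chi_1)\wedge f^*\lambda_{s,r}\big)=O\big(\sqrt{L^{-1}\log L}\big)+O(r),
\]
with constants independent of $r$. Since $b$ vanishes for $|w|\ge1$, the term with $\sigma_s$ tends to zero by \eqref{eq:annulus}. Lemma~\ref{lem:ergodic} therefore gives $\gamma\,T(\chi_1f^*\sigma_r)=O(r)$. Letting $r\to0$ we obtain $\gamma\,\theta_{\chi_1}(0)=0$, so $\gamma=0$. As $T((1-\xi)\om)=O(\eps)$, we conclude that
\[
T(\one_{|w|\le3\eps}\,\om)\to0 .
\]

To finish, choose $\chi_0$ as in Lemma~\ref{lem:zeros} for $I$, with support disjoint from the projection of $\supp\chi_3$. It remains valid after adjoining $w$, it does not depend on $\eps$, and $\chi_0\le\xi^2$. That lemma with $\rho=\eps$ gives $1\le\Lambda n_*+o(1)\le C\theta+o(1)$.
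\end{proof}

\subsection{A density bound}\label{subsec:density}

A nonintegrable $J$ usually has no local holomorphic functions, but we can create them by adjoining solutions.

\begin{lemma}\label{lem:density}
For every $I$ and every compact $K\subset M\setminus\{x_0\}$, the set $\Sigma_I\cap(K\times\C^I)$ is compact and has finite two-dimensional Hausdorff measure. Moreover, some holomorphic function has nonzero slices for a non-null set of values.
\end{lemma}
\begin{proof}
Let $y$ lie over a small neighborhood of $K$, and let $\mathfrak m(r)$ be the mass of $T_I$ in the ball $B_r=B_r(y)$. All constants below are uniform in $y$, and $r$ is small. Put $k=\dim_\C W_I$. Choose functions $h_1,\dots,h_k$ with bounded $C^2$ norms whose differentials at $y$ are an orthonormal basis of $(1,0)$-forms. Then $|\db h_j|\le Cr$ on $B_r$.

For $h=h_j$, adjoin a solution of $\db w=\eta\,\db h$, where $\eta$ is supported in $B_r$ and equals $1$ on $B_{r/2}$. Then $f=h-w$ is holomorphic on $B_{r/2}\times\C$, and $\|dw\|^2\le Cr^2\mathfrak m(r)$ by \eqref{eq:energy}.

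Let $\chi\ge0$ be supported in $B_{r/2}$ and equal to $1$ on $B_{r/4}$, with $|d\chi|\le C/r$. Since $f$ is proper on $\supp\chi\times\C$, formula \eqref{eq:BV} still applies. It shows that the integrable function $\theta_\chi$ has total variation at most $C\mathfrak m(r)/r$. Proposition~\ref{prop:atoms} and the planar Sobolev inequality give
\[
\tfrac\delta2\|\one_{B_{r/4}}df\|^2=\delta\int\mu_c(B_{r/4}\times\C)\,dA\le\int\theta_\chi^2\,dA\le C\,\mathfrak m(r)^2/r^2 .
\]
Now write $dh=df+dw$ and sum over $j$. In terms of $D(r)=\mathfrak m(r)/r^2$ the result is
\begin{equation}\label{eq:decay}
D(r/4)\le C_1\big(D(r)+r^2\big)D(r).
\end{equation}

If $C_1(D(r)+r^2)\le4^{-2k}$ for one $r$, iteration gives $\mathfrak m(r')=O(r'^{\,2k+2})$ as $r'\to0$. If $D(r)$ and $r$ are below a suitable uniform constant, this applies uniformly at all centers in $B_{r/2}(y)$, starting from radius $r/2$. A covering argument then shows that $B_{r/2}(y)$ has no mass.

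Consequently $\mathfrak m(r)\ge c\,r^2$ for all $y\in\Sigma_I$ over $K$ and all small $r$, with a uniform $c>0$. Since the total mass is finite, the first claim follows. If all slices vanished, \eqref{eq:decay} would hold without the term $D(r)^2$, and $T$ would be zero.
\end{proof}

\subsection{A function of degree one}\label{subsec:uniform}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Let $\theta_*$ be the infimum of the numbers $\theta$ for which some $(I,O,f)$ has a non-null set of slices containing an atom of mass at most $\theta$. By the last two results, $\delta\le\theta_*<\infty$. For every $f$, almost every slice is a sum of atoms of mass at least $\theta_*$.

\emph{Step 1: a meromorphic function.}
Choose $(I,O,f)$ and $c$ such that $\mu_c$ has an atom $y$ of mass $\theta<2\theta_*$. By Lemma~\ref{lem:density} and the coarea inequality, we may assume that $\Sigma_I\cap f^{-1}(c)$ is discrete. We may also assume that $\mu_c(\chi)$ is the Lebesgue value of $\theta_\chi$ at $c$ for a countable family of bump functions $\chi$. Translate so that $c=0$. Take $\chi$ in this family, equal to $1$ near $y$, whose support meets $\Sigma_I\cap f^{-1}(0)$ only in $y$. For small $\eps$ we have $\chi=1$ near $\Sigma_I\cap\supp\chi\cap\{|f|\le\eps\}$.

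Adjoin a solution of $\db w=g_\eps(f)\,\db\chi$, obtaining an index set $I'$, and put
\[
F:=\chi/f-w .
\]
This is a holomorphic map to $\PP$ on a neighborhood of $\Sigma_{I'}$. Its differential is bounded on $\Sigma_{I'}$, because the part of $\Sigma_{I'}$ over $\supp\chi$ is compact and $F=-w$ elsewhere. So $F_*T$ is closed, and hence is a constant multiple of $[\PP]$.

To find the constant, let $R\to\infty$ in $T(F^*\sigma_R)$. The region outside $\supp\chi$ contributes $O(R^{-2})$. Over $\supp\chi$ the function $w$ is bounded on $\Sigma_{I'}$, and the homotopy $1/f-\tau w$, $0\le\tau\le1$, shows that the contribution is $T(\chi\,(1/f)^*\sigma_R)$ for large $R$. This tends to $\theta$. Thus $F_*T=\theta[\PP]$.

\emph{Step 2: its inverse.}
Let $I''\supset I'$. Almost every slice of $F$ on $W_{I''}$ has total mass $\theta<2\theta_*$ and no mass over $x_0$. It is therefore a single atom, located at a point which we call $u_{I''}(c)$. Write $u=u_{I''}$.

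Let $\psi$ be a smooth function on $\ovl W_{I''}$ and $\gamma$ a smooth one-form on $\PP$. As in \eqref{eq:BV},
\[
\theta\int(\psi\circ u)\,d\gamma=-T(d\psi\wedge F^*\gamma),\qquad\text{and also}\qquad\|F^*\gamma\|^2=\theta\|\gamma\|^2_{L^2}.
\]
Hence $u\in W^{1,2}(\PP,\ovl W_{I''})$. Moreover $u\circ F$ is the identity at almost every point where $dF(v)\ne0$. We may therefore multiply $d\psi$ by a function and move that factor into $\gamma$. This gives
\begin{equation}\label{eq:pullback}
\theta\int u^*\beta\wedge\gamma=T(\beta\wedge F^*\gamma)
\end{equation}
for all smooth one-forms $\beta$ and all $\gamma\in L^2$. Taking both of type $(1,0)$ shows that $u$ is weakly holomorphic.

Embed $\ovl W_{I''}$ in Euclidean space and extend $J_{I''}$ to a matrix valued function $A$. In local coordinates $x+iy$ we have $\Delta u=(A\circ u)_y\,u_x-(A\circ u)_x\,u_y$. So $u$ is continuous by Wente's lemma \cite{Wente}, and then smooth by elliptic regularity.

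Now take $\beta$ of type $(1,0)$ and $\gamma=\ovl{u^*\beta}$ in \eqref{eq:pullback}. The Cauchy--Schwarz inequality gives $\theta\|u^*\beta\|^2_{L^2}\le\|\beta\|^2$, which says that $\theta[u]\le T_{I''}$. The maps $u_{I''}$ are nonconstant and compatible with the projections. Let $u_M$ be their common projection to $M$. By extremality, $\om(u_M)>0$ and
\[
T_{I''}=[u_{I''}]/\om(u_M).
\]
Each $u_{I''}$ has intersection number zero with the almost complex hypersurfaces $\{w_\alpha=\infty\}$ and is not contained in them. So it avoids them.

\emph{Step 3: separating the branches.}
Let $h$ be a smooth function on $\PP$ which is locally constant near the finite set $u_M^{-1}(x_0)$ and injective on that set. Adjoin a solution of $\db w'=\eta\,F^*\db h$. Here $\eta$ equals $1$ on $u_{I'}(\supp dh)$ and has compact support, away from the fiber over $x_0$, in the region where $F$ is holomorphic. On the resulting level $I''$, the function $w'\circ u_{I''}-h$ is holomorphic on $\PP$, hence constant.

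So $u_{I''}$ passes through $o_{I''}$ at most once. Since $\ell(T)\geq 1$ it does so exactly once, say at $\zeta$, and
\[
1\le\ell_{I''}(T_{I''})\le[\ord_\zeta u_M]_P/\om(u_M).\qedhere
\]
\end{proof}

\section{Obstructions in dimension four}

In this section $\dim M=4$. For curves of index zero with $\gcd(p,q)=1$, the obstruction is due to McDuff--Siegel \cite{MS2,MS3}, under a semipositivity assumption. We remove these hypotheses by choosing a short sphere of least area and detecting it with a Gromov--Witten invariant of a blowup.

\subsection{Generic pairs}\label{subsec:generic}

Fix an admissible pair, and vary $J$ outside disjoint closed neighborhoods of $Y$ and $x_0$, the latter a coordinate ball. Let $\calM(A,p,q)$ be the space of simple spheres in class $A$ with a marked point $\zeta$ at which $\ord_\zeta u\ge(p,q)$, modulo reparametrization. Every such sphere enters the region where $J$ varies. By transversality for jets \cite[\S6]{CM}, \cite{Zehmisch}, a residual set of $J$ has the following properties for all $A$ and all $p,q\ge1$:
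\begin{itemize}
\item $\calM(A,p,q)$ is a manifold of real dimension $2r$, where $r=c_1(A)-p-q$;
\item the curves with a critical point other than $\zeta$ lie in the smooth image of a manifold of dimension $2r-2$.
\end{itemize}
We call such pairs \textbf{generic}. In dimension $2n$ the same argument gives $\sum v_i\le c_1(A)+n-2$ for every simple sphere with a branch of orders $v$.

We also need automatic transversality, as in \cite{HLS}. Suppose that $u$ has orders exactly $(p,q)$ at $\zeta$ and is immersed elsewhere. Let $\mathcal V$ be the modification of $u^*TM$ at $\zeta$ with local frame $z_1\partial_{z_1},z_2\partial_{z_2}$. It has degree $r$. The map $du:T\PP(-\zeta)\to\mathcal V$ vanishes nowhere, so its cokernel is a line bundle $\mathcal N$ of degree $r-1$. For $r\geq 0$, the similarity principle and the index formula give:
\begin{equation}\label{eq:auto}
\parbox{0.82\textwidth}{every real Cauchy--Riemann operator on $\mathcal N$ is an isomorphism when restricted to sections which vanish at $r$ given points.}
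\end{equation}
In particular, evaluation at $r$ additional marked points is a local diffeomorphism to $M^r$ at such a curve.

\subsection{Short spheres obstruct}

We use the following properties of genus zero Gromov--Witten invariants of closed symplectic manifolds \cite{FO,LT}. They are deformation invariant, and they vanish on nonzero classes of nonpositive area. If for one tame structure every stable map satisfying the constraints is a regular simple sphere, then the invariant is the signed count of these spheres.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The implications (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(iv) are trivial, and (iv)$\Rightarrow$(i) is Theorem~\ref{thm:main}. Suppose that (ii) holds and that some generic pair has a short sphere.

By Gromov compactness there is a short sphere of least area. It is simple, since the simple curve underlying a short multiple cover is short. Let $A$ be its class and $(p,q)$ its orders, and put $r=c_1(A)-p-q\ge0$. Choose $\lambda$ with
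\[
\om(A)<\lambda<[(p,q)]_P .
\]
The closed ellipsoid $\{p\mu_1+q\mu_2\le\lambda\}$ lies in $Z_P$. Put $v=(p,q,1,\dots,1)\in\mathbb Z^{2+N}$. By (ii), for all large $N$ the ellipsoid $\hat E=\{\langle v,\mu\rangle\le\lambda\}$ embeds into $M\times\C^N$. Hence it embeds into $W=M\times\mathbb T$ for a large complex torus $\mathbb T$.

\emph{Step 1: point constraints.}
By \S\ref{subsec:generic} we can choose distinct points $x_1,\dots,x_r\ne x_0$ with the following property. The set $\calM_0$ of curves in $\calM(A,p,q)$ with additional marked points mapping to the $x_i$ is nonempty and countable. Each of its elements has orders exactly $(p,q)$ at $\zeta$ and is immersed elsewhere.

\emph{Step 2: an almost complex structure on $W$.}
Choose $(0,1)$-forms $\nu_1,\dots,\nu_N$ on $M$ vanishing near $x_0$, and declare the $dw_j-\nu_j$ to have type $(1,0)$. Every $J$-holomorphic sphere lifts to $W$, uniquely up to translation, and every sphere in $W$ is such a lift.

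Let $u$ be simple, with $u(\zeta)=x_0$, and let $\zeta'\ne\zeta$. The quantities $w_j(\zeta')-w_j(\zeta)$ and $dw_j(\zeta)$ are obtained by integrating $u^*\nu_j$ against nonzero meromorphic one-forms. So they are nonzero complex linear functionals of $\nu_j$. The triples $(u,\zeta,\zeta')$ with $\om(u)\le\om(A)$ form a manifold whose dimension is bounded independently of $N$. By Sard's theorem, for large $N$ and generic $\nu_j$:
\begin{itemize}
\item a lift of a simple sphere of area at most $\om(A)$ passes through $o=(x_0,0)$ at most once;
\item for the lift through $o$ of a curve in $\calM_0$, each $w_j$ has a simple zero at $\zeta$.
\end{itemize}

\emph{Step 3: stable maps in the blowup.}
Let $\wt W\to W$ be a projective toric resolution of the weighted blowup at $o$ with weights $v$, chosen to be an isomorphism away from $o$. Let $\mathcal E$ be the pullback to $\wt W$ of the exceptional $\mathbb Q$-divisor of the weighted blowup. Curves lying over $o$ meet $\mathcal E$ nonpositively. The proper transform of a branch of orders $v'$ meets it with multiplicity $\min_jv'_j/v_j$.

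Since $v$ is primitive, the curves in $\calM_0$ give immersed spheres in $\wt W$ which meet the exceptional locus once, transversely, in the open orbit of the divisor with ray $v$. They all lie in one class $\wt A$, and $\mathcal E\cdot\wt A=1$.

Consider any genus zero stable map in class $\wt A$ with $r$ marked points mapping to the submanifolds $\{x_i\}\times\mathbb T$. Its nonconstant components not lying over $o$ are $k_j$-fold covers of proper transforms $\wt u_j$ of lifts of simple spheres $u_j$. We have
\[
\sum k_j\,\om(u_j)=\om(A)<\lambda\le\lambda\sum k_j\,\mathcal E\cdot\wt u_j .
\]
So $\om(u_j)<\lambda\,\mathcal E\cdot\wt u_j$ for some $j$. The lift of this $u_j$ has just one branch through $o$. If its orders in $M$ are $(p',q')$, then
\[
\om(u_j)<\lambda\min(p'/p,\,q'/q)\le[(p',q')]_P ,
\]
so $u_j$ is short. By minimality it is the only such component, and $k_j=1$. It then has class $A$ and passes through the $x_i$. Also $\mathcal E\cdot\wt u_j\ge1$, so $(p',q')\ge(p,q)$. Thus $u_j\in\calM_0$, and $\wt u_j$ already has class $\wt A$. There are therefore no other nonconstant components. Since the $x_i$ are distinct, there are no constant ones either. So the space of constrained stable maps is exactly $\calM_0$.

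\emph{Step 4: the count.}
Near the open orbit, the vector fields tangent to the exceptional divisor have the frame $z_i\partial_{z_i},w_j\partial_{w_j}$. It follows that the normal bundle of each of our spheres is an extension
\[
0\to\mathcal O(-1)^{\oplus N}\to\wt{\mathcal N}\to\mathcal N\to0 .
\]
The normal Cauchy--Riemann operator preserves the subbundle and is the standard operator there. By \eqref{eq:auto}, the constrained operator is invertible, and it stays invertible along the linear homotopy to its complex linear part. So each sphere is regular and counts positively. The Gromov--Witten invariant of $\wt A$ with these constraints is therefore nonzero.

Here $\wt W$ carries the taming form obtained by making a taming product form standard near $o$, as in Step 2 of Proposition~\ref{prop:HB}, and performing a small toric blowup. On the other hand, we can cut $W$ along the embedded $\hat E$ and resolve by further small toric cuts. Shrinking $\hat E$, moving it to $o$ and rescaling the torus shows that the two symplectic manifolds are deformation equivalent. In the second one, the area of $\wt A$ is arbitrarily close to $\om(A)-\lambda<0$. This is a contradiction.
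\end{proof}

\section{Ellipsoids, polydisks, and balls}

We now prove the remaining statements from the introduction. For an integer $b\ge1$, the moment triangle of $E(1,b)$ is the limit as $e\to0$ of the Delzant trapezoids
\[
\{0\le x\le1,\ 0\le y\le e+b(1-x)\}.
\]
The corresponding closed manifold $M_{b,e}$ is a Hirzebruch surface whose fiber has area $1$ and whose negative section has area $e$. By Corollary~\ref{cor:formula}, $c^\infty_{E(1,b)}=\lim_{e\to0}c^\infty_{M_{b,e}}$.

\begin{proof}[Proof of Corollary~\ref{cor:steps}]
Put $\beta=b+2e$. Let $R\subset M_{b,e}$ be an embedded holomorphic section with $c_1(R)=k+1$. If a class $A$ has intersection number $m$ with the fiber, then
\[
2\om(A)=c_1(A)+(\beta-2)m,\qquad 2A\cdot R=c_1(A)+(k-3)m .
\]
Take $Y=\varnothing$, and choose coordinates at a point of $R$ in which $R=\{z_1=z_2^k\}$. By \eqref{eq:auto}, $R$ persists with orders $(k,1)$ for a nearby generic $J$. It contributes $2\min(a,k)/(k+\beta-1)$ to \eqref{eq:formula}.

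Any other simple sphere, of class $A$ and orders $(p,q)$, satisfies $c_1(A)\ge p+q$. By positivity of intersections it also satisfies $A\cdot R\ge\min(p,kq)$. Put $s=(\beta-2)/(k-3)$, which lies in $(0,1)$ for small $e$. Then $2\om(A)=(1-s)c_1(A)+2s\,A\cdot R$, and therefore
\[
\frac{2\om(A)}{\min(p,aq)}\ge(1-s)\Big(1+\frac1a\Big)+2s\min\Big(1,\frac ka\Big).
\]
We need the right side to be at least $(k+\beta-1)/\min(a,k)$.

For $a=k-x$ with $x\ge0$, this says $x\le2s/(1+s)=(2\beta-4)/(k+\beta-5)$. For $a=k+x$ it says $x\,(s+(\beta-1)/k)\le2s$, which holds if $x\le(2\beta-4)/(2\beta-3)$. Both bounds increase with $\beta$. So $R$ attains the supremum on the stated interval, and we let $e\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The surface $M_{2k,e}$ is symplectomorphic to a product of spheres of areas $1$ and $k+e$ \cite{LM}. This is the closed toric manifold associated with $P(1,k+e)$. Apply Corollary~\ref{cor:formula} and let $e\to0$.
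\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Take $M=\C P^n$ with lines of area one, and let $Y$ be a hyperplane. For generic $J$, a simple sphere of degree $d$ with a branch of orders $v$ has $\sum v_i\le(n+1)d+n-2$. By \cite[Thm.~1.14]{GH}, $c_j^{\rm GH}(Z_P)$ is the maximum of $[v]_P$ over positive integer vectors with $\sum v_i=j+n-1$. Hence $[v]_P\le c^{\rm GH}_{(n+1)d-1}(Z_P)\le d$. So no simple sphere is short, hence no sphere is, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
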